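\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title{Jacobian crosses the border: Polynomial-size circuits for limits of
bounded fanin depth-$4$ circuits \& of sums of powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
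\maketitle

\begin{abstract}
De-bordering asks whether a polynomial that can be \emph{approximated} by small
circuits of some kind can also be \emph{computed} by a small circuit. Dutta,
Dwivedi \& Saxena (FOCS 2021) answered this for depth-$3$ circuits of constant
top fanin, and asked about depth $4$ with constant bottom fanin. We settle their
question in characteristic zero. For all constants $k$ and $\delta$, the class
$\VP$ contains the border of:
\begin{itemize}
\item sums of $k$ products of degree-$\delta$ polynomials
($\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$), and
\item sums of powers of degree-$\delta$ polynomials
($\Sigma{\wedge}\Sigma\Pi^{[\delta]}$, with \emph{unbounded} top fanin).
\end{itemize}
Both results extend to models in which only a transcendence degree is bounded.
The exponent of the circuit size is linear in $k$ and polynomial in $\delta$.

The proof starts from the observation of Agrawal, Saha, Saptharishi \& Saxena
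(STOC 2012) that the Jacobian turns product gates into sums. We use it to obtain
differential equations for the limit polynomial, whose coefficients have few
independent partial derivatives on low-dimensional subspaces. We then show that
this rank bound, which survives limits, by itself implies a small circuit.
\end{abstract}

\section{Introduction}

Most lower bounds for arithmetic circuits rest on a closed condition: some matrix
built from the output polynomial has low rank. Such an argument applies equally
to the limits of the polynomials computed in the model. These limits form the
\emph{border} $\overline{\mathcal{C}}$ of the model $\mathcal{C}$, the basic
object of geometric complexity theory \cite{MS01}. We use the standard algebraic
notion of a limit.

\begin{quote}
A polynomial $f_\eps\in\F(\eps)[\bz]$ \emph{approximates} $f\in\F[\bz]$ if no
coefficient of $f_\eps$ has a pole at $\eps=0$, and putting $\eps=0$ gives $f$.
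A circuit for $f_\eps$ may use arbitrary constants from $\F(\eps)$, including
those with poles.
\end{quote}

How much does a circuit gain from this freedom? One can recover $f$ by expanding
every gate in powers of $\eps$, but the known bound on the required precision is
exponential \cite{B04}. It is open whether $\overline{\VP}=\VP$. Even for very
restricted models the border can behave unexpectedly: every homogeneous
polynomial is approximated by a sum of just \emph{two} long products of linear
polynomials \cite{K20}. Proving that the border of a model has small exact
circuits is called \emph{de-bordering}. Polynomial-size de-bordering is known for
the following models, among others:
\begin{itemize}
\item noncommutative and read-once oblivious branching programs, whose width is
characterized by ranks \cite{N91},
\item sums of powers of linear polynomials ($\Sigma{\wedge}\Sigma$), see
\cite{BDI21},
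\item depth-$3$ circuits of constant top fanin ($\Sigma^{[k]}\Pi\Sigma$)
\cite{DDS21b}.
\end{itemize}
Each of the last two results builds on the one before it. A sum of few powers of
linear polynomials has a small space of partial derivatives, and a basis of that
space gives a branching program. Dutta, Dwivedi and Saxena \cite{DDS21b} reduce
$\Sigma^{[k]}\Pi\Sigma$ to such sums by repeatedly dividing and differentiating.
They turn an approximating circuit of size $s$ into a branching program of size
$s^{2^{O(k)}}$.

This chain breaks once the linear polynomials are replaced by quadratics. The
single power $(z_1^2+\cdots+z_n^2)^n$ already has exponentially many independent
partial derivatives. Nor does it help to rename each quadratic monomial as a new
variable, since the poles in $\eps$ may cancel only after the monomials are put
back. For $\overline{\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}}$, the paper
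\cite{DDS21b} gives quasi-polynomial hitting-sets, and it leaves open the
de-bordering of this class and of
$\overline{\Sigma{\wedge}\Sigma\Pi^{[\delta]}}$. Sums of powers have also been
studied from the side of identity testing and reconstruction
\cite{GKS20,ST26,KST26}. We are not aware of a polynomial, or quasi-polynomial,
circuit upper bound for either border, even for $k=\delta=2$.

\medskip
\noindent\textbf{\large Our contribution - }We show that both borders lie in
$\VP$. The starting point comes from the work of Agrawal, Saha, Saptharishi and
Saxena \cite{ASSS12} on hitting-sets and lower bounds, which followed the use of
algebraic independence in \cite{BMS11}. They observed that the Jacobian of $k$
products, after the products themselves are divided out, is a sum of terms that
each involve only $k$ of the factors. This was applied to depth-$4$ identity
testing in \cite{DDS21a}. We use it for an \emph{upper} bound. It removes all the
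product gates in one step, at a cost that is linear in $k$ in the exponent.

What remains is to compute the limits of those sums. For this we prove a converse
to a lower bound method. The dimension of \emph{affine projections of partials}
was introduced by Garg, Kayal and Saha \cite{GKS20}, and it is small for sums of
powers of low-degree polynomials. We show that \emph{every} polynomial for which
it is that small has a polynomial-size circuit.

\subsection{Two borders (\& one converse)}

Throughout, $\F$ is a field of characteristic zero, $\bz=(z_1,\ldots,z_n)$, and
$n,d,s\ge2$ and $k,\delta\ge1$ are integers. We write $\poly(\delta)$ for a
quantity bounded by $c\,\delta^c$, with $c$ an absolute constant. The circuits we
construct have fanin two, no divisions, and constants from $\F$.

\begin{theorem}\label{thm:products}
Let each of $T_1,\ldots,T_m\in\F(\eps)[\bz]$ be a product of powers of at most
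$s$ polynomials of degree at most $\delta$, and let
$\trdeg_{\F(\eps)}\{T_1,\ldots,T_m\}\le k$. Let $C$ be any polynomial over
$\F(\eps)$. If $C(T_1,\ldots,T_m)$ approximates a polynomial $f$ of degree at
most $d$, then $f$ has a circuit of size $(snd)^{k\cdot\poly(\delta)}$.
\end{theorem}

\noindent Taking $C=T_1+\cdots+T_k$ gives
$\overline{\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}}\subseteq\VP$ for constant $k$ and
$\delta$. The bound does not depend on $m$, on $C$, on the exponents inside the
$T_i$'s, or on the order of approximation. For depth $3$, that is $\delta=1$, the
exponent $2^{O(k)}$ of \cite{DDS21b} becomes $O(k)$, though our output is a
circuit and theirs is a branching program.

In the second model the top fanin is unbounded, and the transcendence degree is
restricted inside each summand, as in \cite{KS17}.

\begin{theorem}\label{thm:sums}
Let $Q_{ij}\in\F(\eps)[\bz]$ have degree at most $\delta$, and let
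$\trdeg_{\F(\eps)}\{Q_{i1},\ldots,Q_{im}\}\le k$ for each $i\in[s]$. Let
$C_1,\ldots,C_s$ be any polynomials over $\F(\eps)$. If
$\sum_{i=1}^s C_i(Q_{i1},\ldots,Q_{im})$ approximates a polynomial $f$ of degree
at most $d$, then $f$ has a circuit of size $(snd^k)^{\poly(\delta)}$.
\end{theorem}

\noindent The case $m=k=1$ gives
$\overline{\Sigma{\wedge}\Sigma\Pi^{[\delta]}}\subseteq\VP$. No non-degeneracy of
the summands is assumed.

Both theorems rest on the following notion. Write $B(a,b):=\binom{a+b}{a}$ for
the number of monomials of degree at most $b$ in $a$ variables.

\begin{definition}\label{def:thin}
Let $\K$ be a field of characteristic zero, $g\in\K(\bz)$, and let
$\bv_0,\ldots,\bv_R$ be $n$-tuples of fresh variables. Define
\[
\rho_g(e,R):=\dim_{\K(\bv)}\ \mathrm{span}
\bigl\{(\partial^\alpha g)(\bv_0+y_1\bv_1+\cdots+y_R\bv_R):|\alpha|=e\bigr\}.
\]
We call $g$ \emph{$(s,\delta,d)$-thin} if $\rho_g(e,R)\le s\cdot B(R,\delta e)$
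for all $0\le e\le d$ and all $R\ge0$.
\end{definition}

\noindent This is the measure of \cite{GKS20}, taken at a generic projection and
extended to rational functions.

\begin{theorem}\label{thm:thin}
Let $g\in\F(\bz)$ be $(s,\delta,d)$-thin. There is a nonzero $h\in\F[\bz]$ such
that, for every $\ba\in\F^n$ with $h(\ba)\ne0$, the function $g$ is defined at
$\ba$ and its degree-$d$ Taylor polynomial at $\ba$ has a circuit of size
$(snd)^{\poly(\delta)}$.
\end{theorem}

\noindent In particular, a thin polynomial of degree at most $d$ has a circuit of
this size.

\subsection{Our ideas}

Suppose that $f_\eps$ depends algebraically on $T_1,\ldots,T_k$. Then its
gradient lies in the row space of the Jacobian of the $T_i$'s, so $f_\eps$
satisfies linear differential equations whose coefficients are Jacobian minors.
The $T_i$'s may become dependent as $\eps\to0$, and their limits may say nothing
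about $f$. So we rescale the \emph{minors} and pass to the limit in the
equations. The limit equations determine $f$ from its restriction to $k$
variables. By the expansion of \cite{ASSS12}, their coefficients are thin.

To compute a thin $g$ at an input $\bx$, we expand $g(\ba+t\bx)$ in $t$, one
order at a time, for all base points $\ba$ of a fixed affine subspace at once.
Thinness is used in three ways. It forces a linear relation among the derivatives
of $g$ along a smaller subspace that contains the direction $\bx$. It ensures
that this relation, which depends on $\bx$, can be read off from the orders
already computed. And it shows that polynomially many base points represent all
the others, so that the work is shared and the cost does not multiply from one
order to the next.

Recovering a polynomial order by order from a differential equation is
reminiscent of \cite{GKSS19}, where a circuit for the equation is given. Here the
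circuit has to find the equation, much as one finds a linear recurrence from the
initial terms of a sequence. Lemma \ref{lem:tilt}, which makes this possible, is
in the spirit of the results of Galligo and Green on generic coordinates (see
\cite{G98}). We prove it directly.

\section{Preliminaries: Jacobian, limits and thin functions}\label{sec:prelim}

We use two classical results.

\begin{fact}[Jacobian criterion, see \cite{BMS11}]\label{fact:jac}
If $\K$ has characteristic zero and $f_1,\ldots,f_m\in\K[\bz]$, then
$\trdeg_\K\{f_1,\ldots,f_m\}$ equals the rank over $\K(\bz)$ of the matrix
$(\partial_cf_i)_{i\in[m],c\in[n]}$, where $\partial_c:=\partial/\partial z_c$.
\end{fact}

\begin{fact}[Division elimination \cite{S73}]\label{fact:div}
Over an infinite field, suppose an $n$-variate polynomial of degree at most $d$
is computed by a circuit of size $\sigma$ that may divide by nonzero rational
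functions. Then it has a division-free circuit of size $\poly(\sigma,n,d)$.
\end{fact}

Call $g\in\F(\eps)(\bz)$ \emph{finite} if $g=P/Q$ for some $P,Q\in\F[\eps,\bz]$
with $\eps\nmid Q$. Its \emph{limit} is $\bar g:=g|_{\eps=0}\in\F(\bz)$. The
finite functions form a ring closed under every $\partial_c$, and
$g\mapsto\bar g$ is a ring homomorphism that commutes with $\partial_c$. Every
nonzero $g\in\F(\eps)(\bz)$ has an \emph{order}: the unique integer $\mu$ such
that $\eps^{-\mu}g$ is finite with a nonzero limit.

Clearly $\rho_{g+g'}\le\rho_g+\rho_{g'}$, and multiplying $g$ by a nonzero
element of $\K$ does not change $\rho_g$. The next two lemmas are proved in
Appendix \ref{app:prelim}.

\begin{lemma}[Limits stay thin]\label{lem:limit}
If $g\in\F(\eps)(\bz)$ is finite and $(s,\delta,d)$-thin over $\F(\eps)$, then
$\bar g$ is $(s,\delta,d)$-thin over $\F$.
\end{lemma}

\begin{lemma}[Low transcendence degree is thin]\label{lem:local}
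Let $\K$ have characteristic zero. Let $Q_1,\ldots,Q_k\in\K[\bz]$ have degree at
most $\delta$, let $P\in\K[\bz]$ have degree at most $p$, and let
$\phi\in\K(\bz)$ be algebraic over $\K(Q_1,\ldots,Q_k)$. Then $P\phi$ is
$\bigl((n+1)^p(d+1)^k,\delta,d\bigr)$-thin.
\end{lemma}

\section{Circuits for thin functions}\label{sec:thin}

Fix an $(s,\delta,d)$-thin $g\in\F(\bz)$, with denominator $q\in\F[\bz]$. The
inputs of our circuit are $\bx=(x_1,\ldots,x_n)$. For a point $\ba$ with
$q(\ba)\neq0$, put
\[
g^{[e]}(\ba;\bx):=[t^e]\,g(\ba+t\bx)
=\sum_{|\alpha|=e}\frac{(\partial^\alpha g)(\ba)}{\alpha!}\,\bx^\alpha,
\]
where $[\cdot]$ extracts a coefficient. We want to compute
$\sum_{e\le d}g^{[e]}(\ba;\bx)$.

\medskip
\noindent\textbf{What the circuit stores - }Let
$\ba_0,\ba_1,\ldots,\ba_R\in\F^n$ with $q(\ba_0)\ne0$, and write
$A(\by):=\ba_0+\sum_{i=1}^Ry_i\ba_i$. The $\ba_i$'s need not be linearly
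independent. Call $\bb\in\F^R$ \emph{regular} if $q(A(\bb))\neq0$, and define
\[
V_e(R):=\mathrm{span}_\F\bigl\{g^{[e]}(A(\bb);\bx):\bb\text{ is regular}\bigr\}
\subseteq\F[\bx].
\]
Appending further vectors $\ba_i$ can only enlarge this space.

\begin{lemma}[Few base points suffice]\label{lem:space}
The space $V_e(R)$ has the following properties.
\begin{enumerate}
\item Its dimension is at most $\rho_g(e,R)$.
\item For any nonzero $H\in\F[\by]$, it is spanned by the $g^{[e]}(A(\bb);\bx)$
with $\bb$ regular and $H(\bb)\ne0$.
\item It contains $[\by^\beta]\,g^{[e]}(A(\bb+\by);\bx)$ for every regular $\bb$
and every $\beta\in\N^R$.
\end{enumerate}
{\em Proof: By duality, see Appendix \ref{app:thin}.}
\end{lemma}

\noindent\textbf{Finding a recurrence - }We now work with generic vectors. Fix
integers $J\ge1$ and $1\le r\le R$. Let $\LL:=\F(\bx,\bv_0,\ldots,\bv_R)$, and
expand
\[
G:=g\Bigl(\bv_0+t\bx+\sum_{i=1}^Ry_i\bv_i\Bigr)
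=\sum_{j,\beta}G_{j,\beta}\,t^j\by^\beta\ \in\ \LL[[t,\by]].
\]
Thus $G_{j,\beta}=[\by^\beta]\,g^{[j]}(\bv_0+\sum_iy_i\bv_i;\bx)$, which lies in
the ring $\F[\bx,\bv,1/q(\bv_0)]$. We differentiate $G$ in all $R+1$ directions,
and then keep only $r+1$ of the variables. For $j\in\N$ and $\beta\in\N^R$ with
$j+|\beta|=J$, let
\[
W_{j,\beta}:=\bigl(\partial_t^{\,j}\partial_\by^{\,\beta}G\bigr)
\big|_{y_{r+1}=\cdots=y_R=0}\ \in\ \LL[[t,y_1,\ldots,y_r]].
\]
There are $B(R,J)$ such pairs $(j,\beta)$. Let $\cW$ be the $\LL$-span of the
$W_{j,\beta}$'s. By the chain rule, each $W_{j,\beta}$ is an $\LL$-linear
combination of the series
$(\partial^\alpha g)(\bv_0+t\bx+\sum_{i\le r}y_i\bv_i)$ with $|\alpha|=J$. Hence
\begin{equation}\label{eq:dimW}
\dim_\LL\cW\le\rho_g(J,r+1).
\end{equation}

\begin{lemma}[Tilting]\label{lem:tilt}
Let $m\ge0$ be an integer.
\begin{enumerate}
\item If $\dim\cW<B(R,J)$, then $W_{J,0}$ is an $\LL$-linear combination of the
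$W_{j,\beta}$'s with $j<J$.
\item If $\dim\cW<B(r,m)$, then no nonzero element of $\cW$ is divisible by $t^m$.
\end{enumerate}
{\em Proof: Move each $\bv_i$ infinitesimally in the direction $\bx$, see
Appendix \ref{app:thin}.}
\end{lemma}

\noindent The first part provides a recurrence in $t$. The second says that the
recurrence can be identified from its first $m$ orders.

\begin{corollary}[One more order]\label{cor:step}
Let $e\ge J$, and suppose that $\rho_g(J,r+1)<\min\{B(R,J),\,B(r,e-J)\}$. Then
\[
G_{e,0}=\mathbf{u}\,M^{-1}\mathbf{w}
\]
for a row vector $\mathbf{u}$, a column vector $\mathbf{w}$ and an invertible
matrix $M$ of dimension less than $B(R,J)$. Each entry of $\mathbf{u}$, $M$ and
$\mathbf{w}$ is a rational number times some $G_{j,\beta}$ with $j<e$.
\end{corollary}
\begin{proof}
By (\ref{eq:dimW}) and Lemma \ref{lem:tilt}(1), $\cW$ has a basis
$W^{(1)},\ldots,W^{(p)}$ chosen among the $W_{j,\beta}$'s with $j<J$. Write
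$W_{J,0}=\sum_lc_lW^{(l)}$. By Lemma \ref{lem:tilt}(2), the basis stays
independent modulo $t^{e-J}$. So there are $p$ monomials $t^i\by^\gamma$, each
with $i<e-J$, whose coefficients in the $W^{(l)}$'s form an invertible matrix $M$
with columns indexed by $l$. Let $\mathbf{w}$ list the coefficients of the same
monomials in $W_{J,0}$. Then $(c_l)_l=M^{-1}\mathbf{w}$.

The coefficient of $t^{e-J}\by^0$ in $W_{J,0}$ is $\frac{e!}{(e-J)!}G_{e,0}$. So
the formula holds with $u_l:=\frac{(e-J)!}{e!}[t^{e-J}\by^0]W^{(l)}$. Finally,
$[t^i\by^\gamma]W_{j,\beta}$ is an integer multiple of $G_{i+j,\beta+\gamma}$,
and $i+j<e$ for each entry that we used. (If $p=0$ then $G_{e,0}=0$, and we take
$\det M=1$.)
\end{proof}

\noindent\textbf{Choosing the dimensions - }The corollary needs $R$ to be large,
while the stored spaces are small only if $R$ is small. The two demands can be
met together, provided that $R$ is allowed to depend on $e$.

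\begin{lemma}[Parameters]\label{lem:param}
For every $e$ with $6\delta\le e\le d$, there are integers $1\le J\le e$ and
$1\le r\le R$ such that
\[
s\cdot B(r+1,\delta J)<\min\{B(R,J),\,B(r,e-J)\}
\qquad\text{and}\qquad
B(R,\delta e)\le(sd)^{\poly(\delta)}.
\]
{\em Proof: Treat small and large $e$ separately, see Appendix \ref{app:thin}.}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
For $6\delta\le e\le d$, take $J_e,r_e,R_e$ from Lemma \ref{lem:param}. Replace
each $R_e$ by $\max_{e\le e'\le d}R_{e'}$, so that $R_e$ is non-increasing in
$e$. The first inequality of the lemma is preserved, since $R_e$ has not
decreased. So is the second, since $B(R_{e'},\delta e)\le B(R_{e'},\delta e')$
for $e\le e'$. Let $N=(snd)^{\poly(\delta)}$ be an upper bound on
$(n+1)^{6\delta}$ and on all the numbers $s\cdot B(R_e,\delta e)$.

As $g$ is thin, Corollary \ref{cor:step} applies to each such $e$ and gives
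$\mathbf{u}_e,M_e,\mathbf{w}_e$. The identity
\begin{equation}\label{eq:adj}
\det(M_e)\cdot G_{e,0}=\mathbf{u}_e\,\mathrm{adj}(M_e)\,\mathbf{w}_e
\end{equation}
holds in $\F[\bx,\bv,1/q(\bv_0)]$. Multiply $\det M_e$ by a power of $q(\bv_0)$
to clear its denominator, view the result as a polynomial in $\bx$, and let
$h_e(\bv)$ be one of its nonzero coefficients. View $q(\bv_0)\prod_eh_e(\bv)$ as
a polynomial in $\bv_1,\bv_2,\ldots$, and let $h(\bv_0)$ be one of its nonzero
coefficients. This is the polynomial $h$ of the theorem. Given $\ba$ with
$h(\ba)\ne0$, put $\ba_0:=\ba$. As $\F$ is infinite, we can fix
$\ba_1,\ba_2,\ldots\in\F^n$ such that
$q(\ba_0)\prod_eh_e(\ba_0,\ba_1,\ldots)\ne0$.

We first build a circuit with divisions. It begins by computing all monomials in
$\bx$ of degree less than $6\delta$, of which there are at most $N$. Then, for
$e=6\delta,\ldots,d$ in turn, it computes a basis of $V_e(R_e)$, as follows.

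The polynomial $H(\by):=h_e(A(\by),\ba_1,\ldots,\ba_{R_e})$ is nonzero, because
$H(0)\ne0$. By Lemma \ref{lem:space}(1,2), $V_e(R_e)$ has a basis of at most $N$
polynomials $g^{[e]}(A(\bb);\bx)$, each with $\bb$ regular and $H(\bb)\ne0$. For
such a $\bb$, substitute $\bv_0=A(\bb)$, and $\bv_i=\ba_i$ for $i\ge1$, in
(\ref{eq:adj}). Then $G_{e,0}$ becomes the desired basis element, and $M_e$
remains invertible over $\F(\bx)$. By Lemma \ref{lem:space}(3), every entry of
$\mathbf{u}_e,M_e,\mathbf{w}_e$ becomes an element of $V_j(R_e)$ for some $j<e$.
If $j<6\delta$, this entry is a combination of the stored monomials. Otherwise it
lies in $V_j(R_j)$, as $R_e\le R_j$, and a basis of that space has been computed.
In both cases it costs $O(N)$ gates. There are $O(N^2)$ entries, and Gaussian
elimination over $\F(\bx)$ computes $\mathbf{u}_eM_e^{-1}\mathbf{w}_e$ from them
with $O(N^3)$ further gates.

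All the bases together thus cost $O(dN^4)$ gates. Each $g^{[e]}(\ba;\bx)$ is a
linear combination of at most $N$ stored polynomials. We add these for $e\le d$
and apply Fact \ref{fact:div} once, to the final output.
\end{proof}

\subsection{The border of sums with unbounded top fanin}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
The $i$-th summand is algebraic over the field generated by a transcendence basis
of $\{Q_{i1},\ldots,Q_{im}\}$. By Lemma \ref{lem:local} with $P=1$, it is
$((d+1)^k,\delta,d)$-thin over $\F(\eps)$. So the sum is
$(s(d+1)^k,\delta,d)$-thin, and by Lemma \ref{lem:limit} so is $f$. Theorem
\ref{thm:thin} gives a circuit of size $(snd^k)^{\poly(\delta)}$ for
$f(\ba+\bx)$, for some $\ba\in\F^n$. Substitute $\bx=\bz-\ba$.
\end{proof}

\section{De-bordering constant transcendence degree depth-$4$ circuits}
\label{sec:products}

Let $f_\eps=C(T_1,\ldots,T_m)$ approximate $f$, as in Theorem
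\ref{thm:products}. If the $T_i$'s have transcendence degree zero, then $f$ is a
constant. Otherwise, after decreasing $k$ and renumbering, assume that
$T_1,\ldots,T_k$ is a transcendence basis. Write
$T_i=\prod_{j=1}^sQ_{ij}^{e_{ij}}$, with each $Q_{ij}$ nonzero and of degree at
most $\delta$. Divide the $i$-th row of the Jacobian by $T_i$, to get the matrix
\[
\Lambda:=\Bigl(\frac{\partial_cT_i}{T_i}\Bigr)_{i\in[k],\,c\in[n]}
=\Bigl(\sum_{j=1}^se_{ij}\frac{\partial_cQ_{ij}}{Q_{ij}}\Bigr)_{i\in[k],\,c\in[n]}.
\]
By Fact \ref{fact:jac}, it has rank $k$. Since the determinant is linear in each
row, the minor of $\Lambda$ on a set $I$ of $k$ columns equals
\begin{equation}\label{eq:expand}
\sum_{j_1,\ldots,j_k\in[s]}e_{1j_1}\cdots e_{kj_k}\cdot
\frac{\det(\partial_cQ_{ij_i})_{i\in[k],\,c\in I}}{Q_{1j_1}\cdots Q_{kj_k}}.
\end{equation}
For linear $Q_{ij}$'s this is the expansion used in \cite[Section 3]{ASSS12}.
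Each numerator has degree at most $k\delta$. So, by Lemma \ref{lem:local}, every
$k\times k$ minor of $\Lambda$ is $(s',\delta,d)$-thin over $\F(\eps)$, where
\[
s':=s^k(n+1)^{k\delta}(d+1)^k.
\]

\begin{lemma}[Equations for the limit]\label{lem:pde}
After a permutation of the variables, there are $(s',\delta,d)$-thin functions
$\omega\ne0$ and $\omega_{ic}$ in $\F(\bz)$, for $1\le i\le k<c\le n$, such that
\begin{equation}\label{eq:pde}
\omega\cdot\partial_cf=\sum_{i=1}^k\omega_{ic}\cdot\partial_if
\qquad\text{for all }k<c\le n.
\end{equation}
\end{lemma}
\begin{proof}
Among the nonzero $k\times k$ minors of $\Lambda$, pick one whose order $\mu$ is
least. Call it $D$, and permute the variables so that it uses the first $k$
columns. Let $D_{ic}$ be the determinant obtained from it on replacing column $i$
by column $c$. By Cramer's rule, $D$ times column $c$ of $\Lambda$ equals the sum
over $i\le k$ of $D_{ic}$ times column $i$.

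The polynomial $f_\eps$ is algebraic over $\F(\eps)(T_1,\ldots,T_k)$. By Fact
\ref{fact:jac}, its gradient lies in the row space of $\Lambda$. Hence
$D\cdot\partial_cf_\eps=\sum_iD_{ic}\cdot\partial_if_\eps$. By the choice of
$\mu$, the functions $\eps^{-\mu}D$ and $\eps^{-\mu}D_{ic}$ are finite. Let
$\omega$ and $\omega_{ic}$ be their limits. Then $\omega\ne0$, equation
(\ref{eq:pde}) holds, and thinness follows from Lemma \ref{lem:limit}.
\end{proof}

\noindent Equations (\ref{eq:pde}) carry the values of $f$ from a $k$-dimensional
subspace to the whole space. On that subspace $f$ has only $d^{O(k)}$
coefficients, which can be built into the circuit. This is why the outer
polynomial $C$ plays no role.

\begin{lemma}[Transport]\label{lem:transport}
Let $f$ have degree at most $d$ and satisfy (\ref{eq:pde}). Suppose that $\omega$
and all the $\omega_{ic}$'s are defined at $\ba\in\F^n$, that $\omega(\ba)\ne0$,
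and that their degree-$d$ Taylor polynomials at $\ba$ have circuits of size at
most $\sigma$. Then $f$ has a circuit of size $\poly(\sigma,n,d^k)$.\\
{\em Proof: Solve the equations as power series in $k+1$ variables, see Appendix
\ref{app:products}.}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:products}]
Apply Theorem \ref{thm:thin} to each of the functions of Lemma \ref{lem:pde}. As
$\F$ is infinite, there is a point $\ba$ at which neither the numerator of
$\omega$ nor any of the resulting polynomials $h$ vanishes. Lemma
\ref{lem:transport} then applies with $\sigma=(s'nd)^{\poly(\delta)}$, and gives
a circuit of size $(snd)^{k\cdot\poly(\delta)}$ for $f$.
\end{proof}

\section{Conclusion}

Figure \ref{fig:table} summarizes the bounds. Our construction nests up to $d$
matrix inversions, so it yields circuits and not branching programs. Do the two
borders have polynomial-size branching programs, as they do for $\delta=1$?

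The degree bound on the bottom polynomials enters through Lemma \ref{lem:local}.
With arbitrary \emph{sparse} polynomials at the bottom, the argument of Section
\ref{sec:products} still reduces the problem to limits of sums of the form
(\ref{eq:expand}), but we do not know how to compute those. Small characteristic
is also left open, since Fact \ref{fact:jac} and the proofs of Lemmas
\ref{lem:local}, \ref{lem:tilt} and \ref{lem:transport} use characteristic zero.

Finally, Theorem \ref{thm:thin} never uses a circuit for $g$, and the constants
in its proof come from generic choices and linear algebra. It would be natural to
develop it into a reconstruction algorithm, and to ask which other lower bound
measures have such a converse.

\begin{figure}[ht]
\caption{Size of an exact computation of an $n$-variate degree-$d$ polynomial
that is approximated in size $s\ge n,d$. A dash means that we know of no earlier
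quasi-polynomial bound.}
\label{fig:table}
\centering\small
\medskip
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Approximating model} & \textbf{Earlier (branching programs)} &
\textbf{Here (circuits)}\\\hline
$\Sigma^{[k]}\Pi\Sigma$ & $s^{2^{O(k)}}$ \cite{DDS21b} & $s^{O(k)}$\\\hline
$\Sigma{\wedge}\Sigma\Pi^{[\delta]}$, $\delta\ge2$ & -- &
$s^{\poly(\delta)}$\\\hline
$\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$, $k,\delta\ge2$ & -- &
$s^{k\cdot\poly(\delta)}$\\\hline
$C(T_1,\ldots,T_m)$, $T_i\in\Pi\Sigma\Pi^{[\delta]}$, $\trdeg\le k$ & -- &
$s^{k\cdot\poly(\delta)}$\\\hline
\end{tabular}
\end{figure}

\appendix

\section{Deferred Proofs}

We write $1_i$ for the $i$-th unit exponent vector.

\subsection{Preliminaries: Jacobian, limits and thin functions}\label{app:prelim}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
We show that $\rho_{\bar g}(e,R)\le\rho_g(e,R)$. The substitution
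$\bz\mapsto\bv_0+\sum_iy_i\bv_i$ sends nonzero polynomials to nonzero
polynomials. So the image of each $\partial^\alpha g$ has no pole at $\eps=0$,
and its value there is the image of $\partial^\alpha\bar g$. Take any
$\rho_g(e,R)+1$ exponent vectors $\alpha$ with $|\alpha|=e$. The corresponding
images satisfy a nontrivial linear relation over $\F(\bv)(\eps)$. Multiply the
relation by a power of $\eps$ so that no coefficient has a pole at $\eps=0$ and
some coefficient is nonzero there. Putting $\eps=0$ gives a nontrivial relation
over $\F(\bv)$ among the images of the $\partial^\alpha\bar g$'s.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
By passing to a transcendence basis, which only decreases $k$, assume that
$Q_1,\ldots,Q_k$ are algebraically independent. The field
$E:=\K(Q_1,\ldots,Q_k,\phi)$ is a finite separable extension of
$\K(Q_1,\ldots,Q_k)$. So the derivations $\partial/\partial Q_i$ extend uniquely
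to derivations $D_i$ of $E$, and the $D_i$'s commute. The maps $\partial_c$ and
$\sum_i(\partial_cQ_i)D_i$ are derivations from $E$ to $\K(\bz)$ that agree on
$\K(Q_1,\ldots,Q_k)$. Hence they agree on $E$.

We claim that every derivative of $P\phi$ of order $e$ is a sum of terms
\[
(\partial^\alpha P)\cdot(D^\eta\phi)\cdot U,
\qquad |\eta|\le e,\quad U\in\K[\bz],\quad\deg U\le\delta e.
\]
This is clear for $e=0$. Applying $\partial_c$ to such a term gives
\[
(\partial^{\alpha+1_c}P)(D^\eta\phi)\,U
+(\partial^\alpha P)(D^\eta\phi)\,\partial_cU
+\sum_i(\partial^\alpha P)(D^{\eta+1_i}\phi)\,U\,\partial_cQ_i,
\]
so the claim follows by induction.

At most $(n+1)^p$ vectors $\alpha$ have $\partial^\alpha P\ne0$. For $e\le d$
there are at most $(d+1)^k$ vectors $\eta$. After the substitution
$\bz\mapsto\bv_0+\sum_iy_i\bv_i$, each $U$ becomes a $\K(\bv)$-linear combination
of the $B(R,\delta e)$ monomials in $\by$ of degree at most $\delta e$. The
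product of these three counts bounds $\rho_{P\phi}(e,R)$.
\end{proof}

\subsection{Circuits for thin functions}\label{app:thin}

\begin{proof}[Proof of Lemma \ref{lem:space}]
To a linear functional $\psi$ on the forms of degree $e$ in $\bx$, associate the
rational function
\[
\Psi(\by):=\sum_{|\alpha|=e}\frac{\psi(\bx^\alpha)}{\alpha!}\,
(\partial^\alpha g)(A(\by))\ \in\ \F(\by).
\]
Its value at a regular $\bb$ is $\psi\bigl(g^{[e]}(A(\bb);\bx)\bigr)$. As $\F$ is
infinite, the following are equivalent: $\psi$ vanishes on $V_e(R)$; $\Psi=0$;
$\Psi$ vanishes at all regular $\bb$ with $H(\bb)\ne0$. This proves part 2. If
$\Psi=0$, then all Taylor coefficients of $\Psi$ at a regular $\bb$ vanish. These
are the values of $\psi$ on the polynomials in part 3, which therefore lie in
$V_e(R)$.

The equivalence also shows that $\dim V_e(R)$ is the rank of the map
$\psi\mapsto\Psi$. This is the dimension of the span of the functions
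$(\partial^\alpha g)(A(\by))$ with $|\alpha|=e$. Each $q^{e+1}\partial^\alpha g$
is a polynomial, and $q(A(\by))\ne0$. So the dimension equals the rank of the
matrix of $\by$-coefficients of the polynomials
$(q^{e+1}\partial^\alpha g)(A(\by))$. With $\bv_i$ in place of $\ba_i$, the same
matrix has rank $\rho_g(e,R)$. Specializing cannot increase the rank, and part 1
follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tilt}]
For $i\in[R]$, consider the derivation
$\Theta_i:=\sum_{c=1}^nx_c\,\partial/\partial v_{i,c}$ of $\LL$, and let it act
on power series coefficient-wise. The chain rule gives
$\Theta_iG=y_i\,\partial_tG$. So the operator $\Theta_i-y_i\partial_t$ kills $G$.
It commutes with $\partial_t$, and with $\partial_{y_l}$ for $l\ne i$, while
\[
(\Theta_i-y_i\partial_t)\,\partial_{y_i}
=\partial_{y_i}(\Theta_i-y_i\partial_t)+\partial_t.
\]
Therefore it maps $\partial_t^{\,j}\partial_\by^{\,\beta}G$ to
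$\beta_i\,\partial_t^{\,j+1}\partial_\by^{\,\beta-1_i}G$.

Now put $y_{r+1}=\cdots=y_R=0$. Define $\Delta_i:=\Theta_i-y_i\partial_t$ for
$i\le r$, and $\Delta_i:=\Theta_i$ for $i>r$. For every $c\in\LL$ we get
\begin{equation}\label{eq:raise}
\Delta_i(c\,W_{j,\beta})
=\Theta_i(c)\,W_{j,\beta}+c\,\beta_i\,W_{j+1,\beta-1_i},
\end{equation}
where the last term is absent if $\beta_i=0$. In particular
$\Delta_i\cW\subseteq\cW$.

\emph{Part 1.} The hypothesis gives a nontrivial relation
$\sum c_{j,\beta}W_{j,\beta}=0$. Let $j^*$ be the largest $j$ that occurs in it
with a nonzero coefficient, and choose the relation so that $j^*$ is as large as
possible. Suppose that $j^*<J$. Pick $\beta$ with $c_{j^*,\beta}\ne0$. As
$|\beta|=J-j^*>0$, some $\beta_i$ is positive. Apply $\Delta_i$ to the relation.
By (\ref{eq:raise}), we obtain a relation in which $W_{j^*+1,\beta-1_i}$ has the
coefficient $\beta_ic_{j^*,\beta}\ne0$. This contradicts the choice of $j^*$. So
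$j^*=J$, and the only pair with $j=J$ is $(J,0)$.

\emph{Part 2.} Suppose that $0\ne W\in\cW$ is divisible by $t^m$. Write
$W=t^{\nu}w+O(t^{\nu+1})$, where $\nu\ge m$ and
$0\ne w\in\LL[[y_1,\ldots,y_r]]$. The operators $\Theta_i$ do not lower the order
in $t$. So, for $\gamma\in\N^r$ with $|\gamma|\le\nu$,
\[
\Delta_1^{\gamma_1}\cdots\Delta_r^{\gamma_r}W
=(-1)^{|\gamma|}\frac{\nu!}{(\nu-|\gamma|)!}\,\by^\gamma w\;t^{\nu-|\gamma|}
+O(t^{\nu-|\gamma|+1}).
\]
These $B(r,\nu)$ elements of $\cW$ are linearly independent over $\LL$. Indeed,
in a nontrivial relation among them, the terms with the largest $|\gamma|$ would
give a nonzero polynomial in $\by$ whose product with $w$ is zero. That is
impossible in the domain $\LL[[y_1,\ldots,y_r]]$. Hence
$\dim\cW\ge B(r,\nu)\ge B(r,m)$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:param}]
The function $B$ is symmetric and non-decreasing in each argument. Splitting a
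monomial between two sets of variables shows that
$B(a+a',b)\le B(a,b)B(a',b)$. The usual bounds
$(1+\theta)^a\le B(a,\theta a)\le(3(1+\theta))^a$ give, for integers $a\ge1$ and
$\theta\ge4$,
\begin{equation}\label{eq:binom}
\theta^a<B(a,\theta a)\le\theta^{2a}.
\end{equation}
Put $\lambda:=7\delta$ and $S:=\lambda sd$. For $J\le d$ we have
\[
s\cdot B(r+1,\delta J)\le s(\delta J+1)\cdot B(r,\delta J)\le S\cdot B(r,\delta J).
\]
So it suffices to achieve $S\cdot B(r,\delta J)<\min\{B(R,J),B(r,e-J)\}$ and
$B(R,\delta e)\le S^{\poly(\delta)}$.

For an integer $u\ge1$, let $\theta_u:=\max\{\lambda,\lceil S^{1/u}\rceil\}$.
Then $S\le\theta_u^{\,u}\le\lambda^uS$. Let $\ell$ be the least integer with
$\lambda^\ell\ge S$. Then $\theta_\ell=\lambda$ and $\lambda^\ell\le S^2$.

\emph{Case 1: $e<\lambda^8\ell$.} Let $u:=\lfloor e/(6\delta)\rfloor\ge1$, so
that $6\delta u\le e\le12\delta u$. With $\theta:=\theta_u$, take
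\[
J:=u,\qquad r:=\theta^2u,\qquad R:=\theta^{5\delta}u.
\]
By (\ref{eq:binom}),
\[
S\cdot B(r,\delta J)\le\theta^uB(r,u)^\delta\le\theta^{5\delta u}<B(R,J).
\]
Since $e-J\ge5\delta u$ and $r\ge\theta\cdot5\delta u$, we also get
$B(r,e-J)>\theta^{5\delta u}$. Finally,
$B(R,\delta e)\le B(R,u)^{12\delta^2}\le\theta^{120\delta^3u}$, and
$\theta^u\le\lambda^{\lambda^8\ell}S\le S^{2\lambda^8+1}$.

\emph{Case 2: $e\ge\lambda^8\ell$.} Let $u$ be the least positive integer with
$e\ge\theta_u^{\,8}u$. As $\ell$ has this property, $u\le\ell$. With
$\theta:=\theta_u$, take
\[
J:=\theta^2u,\qquad r:=u,\qquad R:=7u.
\]
Since $\delta J\le\theta^3u$, inequality (\ref{eq:binom}) gives
$S\cdot B(r,\delta J)\le\theta^{7u}$. Since $J\ge\theta R$, it gives
$B(R,J)>\theta^{7u}$. Since $e-J\ge\theta^7u$, it gives $B(r,e-J)>\theta^{7u}$.
It remains to bound
\[
B(R,\delta e)\le B(u,e)^{7\delta}\le\bigl((e+1)\,B(u-1,e)\bigr)^{7\delta}.
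\]
Here $e+1\le S$. If $u=1$ then $B(u-1,e)=1$. Otherwise
$e<\theta_{u-1}^{\,8}(u-1)$ by the minimality of $u$, and so
$B(u-1,e)\le\theta_{u-1}^{\,16(u-1)}\le(\lambda^\ell S)^{16}\le S^{48}$.
\end{proof}

\subsection{De-bordering constant transcendence degree depth-$4$ circuits}
\label{app:products}

\begin{proof}[Proof of Lemma \ref{lem:transport}]
Let $\mathbf{p}:=\ba+(y_1,\ldots,y_k,tx_{k+1},\ldots,tx_n)$, and define
\[
F:=f(\mathbf{p}),\qquad\Omega:=\omega(\mathbf{p}),\qquad
\Omega^{(i)}:=\sum_{c>k}x_c\,\omega_{ic}(\mathbf{p}).
\]
View these as power series in $t,y_1,\ldots,y_k$ with coefficients in
$\F[x_{k+1},\ldots,x_n]$, and let a subscript $j,\beta$ denote the coefficient of
$t^j\by^\beta$. The series $F$ is a polynomial of total degree at most $d$ in
$t,\by$. Equations (\ref{eq:pde}) and the chain rule give
\begin{equation}\label{eq:transport}
\Omega\cdot\partial_tF=\sum_{i=1}^k\Omega^{(i)}\cdot\partial_{y_i}F.
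\end{equation}

Up to total degree $d$ in $t,\by$, the series $\Omega$ and $\Omega^{(i)}$ do not
change if $\omega$ and the $\omega_{ic}$'s are replaced by their Taylor
polynomials. So interpolation on a grid of $(d+1)^{k+1}$ points computes all the
$\Omega_{j,\beta}$ and $\Omega^{(i)}_{j,\beta}$ with $j+|\beta|\le d$, in size
$\poly(\sigma,n,d^k)$.

The coefficients $F_{0,\beta}$ are constants in $\F$. For $j+|\beta|<d$,
comparing the coefficients of $t^j\by^\beta$ in (\ref{eq:transport}) gives
\[
(j+1)\,\omega(\ba)\,F_{j+1,\beta}
=\sum_{i=1}^k\sum_{(l,\gamma)}(\gamma_i+1)\,
\Omega^{(i)}_{j-l,\beta-\gamma}\,F_{l,\gamma+1_i}
-\sum_{(l,\gamma)\ne(j,\beta)}(l+1)\,
\Omega_{j-l,\beta-\gamma}\,F_{l+1,\gamma},
\]
where $0\le l\le j$ and $0\le\gamma\le\beta$ coordinate-wise. Order the
coefficients of $F$ by their degree in $t$, and break ties by their degree in
$\by$. Every coefficient of $F$ on the right has total degree at most $d$ and
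precedes $F_{j+1,\beta}$. As $(j+1)\,\omega(\ba)$ is a nonzero constant, all the
coefficients of $F$ are computed with $d^{O(k)}$ further gates. Finally,
$f(\ba+\bx)=\sum_{j,\beta}F_{j,\beta}\,x_1^{\beta_1}\cdots x_k^{\beta_k}$, and we
substitute $\bx=\bz-\ba$.
\end{proof}

\end{document}
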